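# Three-Dimensional Onions and Dynamic Planar Nearest Neighbors

Claude

*Autonomous unpublished manuscript*

## Abstract

We improve the two best-known applications of Chan's dynamic three-dimensional convex hull structure. First, we compute the convex layers of $n$ points in $\mathbb R^3$ in $O(n\log^2 n)$ expected time. The previous bound was $O(n\log^4 n)$. Second, we maintain a planar point set under insertions, deletions and exact Euclidean nearest-neighbor queries in $O(\log^{1+\varepsilon}n)$ amortized time per operation, for any fixed $\varepsilon>0$. The previous bounds were $O(\log^2 n)$ for insertions and queries and $O(\log^4 n)$ for deletions. The second result is optimal up to the factor $\log^\varepsilon n$.

## 1. Introduction

The *convex layers*, or *onion*, of a point set are obtained by repeatedly removing the vertices of its convex hull. In the plane they can be computed in $O(n\log n)$ time [Cz85]. Löffler and Mulzer [LM14] close their paper on planar onions by noting that three-dimensional onions are not well understood. The best algorithm then took $O(n\log^6n)$ expected time and used Chan's dynamic convex hull structure [Ch10]. Refinements of that structure [KMRSS20, Ch20] give the current bound of $O(n\log^4 n)$.

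The same structure gives the best bounds for dynamic planar nearest-neighbor searching. Whether logarithmic time per operation is possible here is a long-standing question [TOPP].

| | Query | Insertion | Deletion |
|---|---|---|---|
| Agarwal–Matoušek [AM95] | $\log n$ | $n^\varepsilon$ | $n^\varepsilon$ |
| Chan [Ch10] | $\log^2n$ | $\log^3n$ | $\log^6n$ |
| Kaplan et al. [KMRSS20] | $\log^2n$ | $\log^3n$ | $\log^5n$ |
| Chan [Ch20] | $\log^2n$ | $\log^2n$ | $\log^4n$ |
| Trade-off (see [dBS23]) | $\log^2n/\log\log n$ | $\log^{3+\varepsilon}n$ | $\log^{5+\varepsilon}n$ |
| **This paper** | $\log^{1+\varepsilon}n$ | $\log^{1+\varepsilon}n$ | $\log^{1+\varepsilon}n$ |

Iacono and Nekrich [IN25] achieve $O(\log n)$ query time and $O(\log^{1+\varepsilon}n)$ update time when there are no deletions, or when deletion times are known in advance. Wang [Wa26] announced an improvement of nearly one logarithmic factor for both problems, but has since reported an error that invalidates it.

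We prove the following two theorems.

**Theorem 1.** The convex layers of $n$ points in $\mathbb R^3$, no four coplanar, can be computed by a Las Vegas algorithm in $O(n\log^2n)$ expected time.

**Theorem 2.** For every fixed $\varepsilon>0$, a set of $n$ points in the plane can be maintained under arbitrary online insertions, deletions and exact Euclidean nearest-neighbor queries in $O(\log^{1+\varepsilon}n)$ amortized time per operation, using $O(n\log^{1+\varepsilon}n)$ space.

We use the real RAM with constant-degree algebraic primitives, as in [AES99, KMRSS20]. In the algebraic computation tree model, element distinctness gives a lower bound of $\Omega(\log n)$ per operation for the problem in Theorem 2.

The query time in Theorem 2 is amortized, whereas the earlier query times are worst-case, and our constants are very large. Theorem 2 does not cover general three-dimensional hulls. Theorem 1 remains one logarithmic factor above the $\Omega(n\log n)$ lower bound.

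The two proofs are independent. Section 2 proves Theorem 1, and Sections 3–6 prove Theorem 2.

## 2. Convex layers in three dimensions

The algorithm rests on two observations. During peeling, the hull of a random sample can be recomputed in every round, because these hulls have linear expected total size. Moreover, detecting when a point leaves such a hull reduces to an expected constant number of *planar* dynamic hull problems.

We use three known structures.

- A convex polytope in $\mathbb R^3$ can be preprocessed in linear time so that its point nearest to a query point is found in $O(\log n)$ time [DK90].
- After $O(s\log s)$ expected preprocessing of $s$ points in $\mathbb R^3$, the $z$ points in a query halfspace can be reported in $O(\log s+z)$ time [AC09].
- A planar point set can be maintained under insertions, deletions and extreme-point queries in $O(\log n)$ amortized time [BJ02].

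### 2.1 Samples and anchors

Let $P_0=P$, and obtain $P_{t+1}$ from $P_t$ by removing the vertices of its hull. Put $h=\lceil\log_2n\rceil$. Let $R_0=P$. For $1\le i\le h$, obtain $R_i$ from $R_{i-1}$ by keeping each point independently with probability $1/2$. Put $R_{h+1}=\emptyset$, and write
$$Q_{i,t}=\operatorname{conv}(R_i\cap P_t).$$

A point $p\in P_t$ is *$i$-exposed* in round $t$ if it is not in the interior of $Q_{i,t}$. By general position, this is equivalent to $p\notin\operatorname{conv}((R_i\cap P_t)\setminus\{p\})$. An $i$-exposed point is also $(i+1)$-exposed, and it stays $i$-exposed until it is removed.

Let $W_{i,t}$ be the set of $(i+1)$-exposed points of $R_i\cap P_t$. It contains all vertices of $Q_{i,t}$, so $Q_{i,t}=\operatorname{conv}W_{i,t}$.

Suppose $p$ first becomes $(i+1)$-exposed in round $t$. We choose a closed halfspace $H$ with $p$ on its boundary, as follows.

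- If $Q_{i+1,t}$ is empty, $H$ is arbitrary.
- If $p\in R_{i+1}$, then $p$ is a vertex of $Q_{i+1,t}$. Choose $H$ with $H\cap Q_{i+1,t}=\{p\}$.
- Otherwise let $z$ be the point of $Q_{i+1,t}$ nearest to $p$, and take $H=\{y:(y-p)\cdot(p-z)\ge0\}$.

The *$i$-anchors* of $p$ are the points of $(H\cap R_i\cap P_t)\setminus\{p\}$. They all belong to $W_{i,t}$, since $H$ misses the interior of $Q_{i+1,t}$.

**Lemma 3.** Let $t'\ge t$ and $p\in P_{t'}$, and suppose $Q=Q_{i,t'}$ is three-dimensional. Then $p$ is $i$-exposed in round $t'$ if and only if

(a) none of its $i$-anchors remains, or

(b) $p$ lies in the closed outer halfspace of a facet of $Q$ incident to one of its $i$-anchors.

*Proof.* Each condition clearly implies that $p$ is not interior to $Q$. Conversely, suppose that $p$ is exposed and some anchor remains.

If $p$ is a vertex of $Q$, then $H$ contains another point of $Q$, and hence a neighbor of $p$ on $Q$. This neighbor is an anchor, and a facet containing both points satisfies (b).

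Otherwise $p\notin Q$. Take $p$ as the origin and write $H=\{g_1\ge0\}$ with $g_1$ linear. Let $g_0$ be a linear function that is negative on $Q$, and put $g_\theta=(1-\theta)g_0+\theta g_1$. Since an anchor remains, $\max_Qg_1\ge0$. So $\max_Qg_\theta=0$ for some $\theta\in(0,1]$, attained at a vertex $v$. Since $g_0(v)<0$, we have $g_1(v)\ge0$, so $v$ is an anchor. The point $p$ lies on a plane supporting $Q$ at $v$. It is therefore not strictly inside all facets incident to $v$. ∎

### 2.2 The algorithm

For each $i$ and each $v\in R_i$, we store the points that have $v$ as an $i$-anchor and are not yet $i$-exposed. We need to report those lying in a halfspace whose boundary passes through $v$.

Choose coordinates so that all points have different heights. Project the stored points from $v$ onto the horizontal planes one unit above and one unit below $v$. In each plane the query becomes a halfplane query. Two planar dynamic hulls therefore let us report and delete $z$ points in $O((1+z)\log n)$ amortized time.

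All points become $(h+1)$-exposed in round $0$. In round $t$, do the following for $i=h,h-1,\dots,0$.

1. Update the list $W_{i,t}$. From scratch, compute $Q_{i,t}$, its nearest-point structure, and a halfspace reporting structure for $W_{i,t}$.
2. For every point that has just become $(i+1)$-exposed, find its $i$-anchors and store the point at each of them.
3. For every facet of $Q_{i,t}$, query the structures of its three vertices with its closed outer halfspace. Declare the reported points $i$-exposed, along with all waiting points that have no anchor left. Remove these points from all their anchors' structures. If $Q_{i,t}$ is not three-dimensional, declare all waiting points $i$-exposed.

Finally, output $Q_{0,t}$, remove its vertices, and decrement the anchor counts of the points stored at them.

The algorithm is correct by Lemma 3. If $A$ is the total number of anchors over all points and levels, its expected running time is
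$$O(\log n)\cdot\mathbb E\Big[nh+A+\sum_{i,t}|W_{i,t}|\Big].\tag{1}$$

### 2.3 Analysis

The next two proofs use the sampling arguments of Clarkson and Shor [CS89] and of Gärtner and Welzl [GW01].

**Lemma 4.** For each $i$, we have $\mathbb E\sum_t|W_{i,t}|\le32n$.

*Proof.* For $i=h$, there are at most $n$ rounds and $\mathbb E|R_h|\le1$. Now let $i<h$ and $\pi=2^{-(i+1)}$.

Fix $t$ and a point $p$ that is removed in round $t+s$, where $s\ge 0$. Every open halfspace containing $p$ contains a vertex of each of the $s$ layers removed in rounds $t,\dots,t+s-1$.

Consider a nonempty $S\subseteq P_t\setminus\{p\}$ with $p\notin\operatorname{conv}S$. Let $z$ be the point of $\operatorname{conv}S$ nearest to $p$. Let $F(S)$ be the vertex set of the face containing $z$ in its relative interior. The set $F=F(S)$ has at most three points and determines $z$. Define
$$V(F)=\{y\in P_t\setminus\{p\}:(y-z)\cdot(p-z)>0\}.$$
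For $S=\emptyset$, put $F(S)=\emptyset$ and $V(\emptyset)=P_t\setminus\{p\}$. In all cases $|V(F)|\ge s$. Moreover, $F(S)=F$ holds exactly when $F\subseteq S$ and $S\cap V(F)=\emptyset$.

Write $\Pr_\pi$ for sampling $S$ at rate $\pi$. Since $1-\pi\le(1-\pi/2)^2$,
$$\Pr\nolimits_\pi[F(S)=F]=\pi^{|F|}(1-\pi)^{|V(F)|}\le8(1-\pi/2)^s\,\Pr\nolimits_{\pi/2}[F(S)=F].$$
Summing over $F$ shows that $p$ is $(i+1)$-exposed in round $t$ with probability at most $8(1-\pi/2)^s$. Independently, $p\in R_i$ with probability $2\pi$. The expected contribution of $p$ over all rounds is thus at most $16\pi\sum_{s\ge0}(1-\pi/2)^s=32$. ∎

**Lemma 5.** $\mathbb EA=O(n\log n)$.

*Proof.* Level $h$ contributes at most $n\,\mathbb E|R_h|\le n$. Now let $i<h$ and $\pi=2^{-(i+1)}$.

First fix $p$ and condition on $p\notin R_{i+1}$. For $S\subseteq P\setminus\{p\}$, let $t(S)$ be the first round with $p\notin\operatorname{conv}(S\cap P_t)$. Let $d(S)$ be the distance from $p$ to that hull, or $\infty$ if it is empty. Put $\phi(S)=(t(S),d(S))$.

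At most seven points of $S$ change $\phi(S)$ when removed individually. Indeed, four points certify that $p$ is in the hull in round $t(S)-1$, if that round exists, and three points span the nearest point in round $t(S)$.

Take $S=R_{i+1}$. Every $i$-anchor $x$ of $p$ lies outside $S$ and satisfies $\phi(S\cup\{x\})\ne\phi(S)$, because adding $x$ increases $t(S)$ or decreases $d(S)$. Given $S$, a point outside $S$ belongs to $R_i$ with probability $\pi/(1-\pi)$. The expected number of $i$-anchors of $p$ is therefore at most
$$\frac{\pi}{1-\pi}\sum_x\Pr[x\notin S,\ \phi(S\cup\{x\})\ne\phi(S)]=\sum_x\Pr[x\in S,\ \phi(S\setminus\{x\})\ne\phi(S)]\le7.$$

Now consider the points $p\in R_{i+1}$. Their anchor sets are disjoint from $R_{i+1}$. Given $R_i$, there are $O(n^5)$ sets of the form $(H\cap R_i\cap P_t)\setminus\{p\}$. One of size $a$ misses $R_{i+1}$ with probability $2^{-a}$. So with probability $1-O(n^{-2})$, all these anchor sets have size at most $7\log_2n$. Since $\sum_i\mathbb E|R_{i+1}|\le n$, they contribute $O(n\log n)$ in expectation over all levels. ∎

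Substituting Lemmas 4 and 5 into (1) proves Theorem 1.

## 3. Nearest neighbors: overview and tools

We call the stored points *sites*. We use the logarithmic method [BS80] with base $n^{1/J}$, where $J$ is a large constant, so there are only $J$ levels. Each level is divided into fat cells with $n^{O(1/J)}$ sites each, which are stored recursively.

The goal is to search only $O(1)$ cells per level, with a constant *independent of $J$*. This gives a recurrence of the form
$$\tau(n)\le O(J)\,\tau(n^{O(1/J)})+O_J(\log n),$$
whose solution is $O(\log^{1+\varepsilon}n)$ for large $J$.

The obstacle is that a large empty disk can pass close to many cells. We therefore divide the sites of each cell into *pods*. When an empty disk reaches pods in too many cells, we remove some of these pods and reinsert their sites. A planarity argument shows that this happens rarely, unless deletions have already emptied a pod and can pay for it.

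Reinsertion comes from [AM95, Ch10], and the recursion is in the spirit of [Ch01]. The main new ingredient is the bound on these query-triggered reinsertions (Lemmas 6 and 8).

### Fat cells

Duncan, Goodrich and Kobourov [DGK00] give a class of convex polygons with at most six sides, which we call *fat*. For absolute constants $\alpha$ and $\beta<1$, it has the following properties.

- It includes the axis-parallel rectangles with side ratio at most $2$.
- A fat polygon of diameter $d$ contains a disk of radius $d/\alpha$.
- A fat polygon containing $s$ points can be cut into at most three fat polygons, each receiving at most $\beta s$ points. Points on a cut may be assigned to either side.

Recursive cutting takes $O(s\log s)$ time. Stopping at $K/2$ points gives $O(1+s/K)$ polygons. To see this, note that each internal node with at most one internal child passes $\Omega(K)$ points to leaves, and such nodes are at least half of all internal nodes.

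Put $\lambda=\lceil4\alpha^2\rceil$. Closed fat polygons with disjoint interiors have the following property.

> **(Density)** A closed disk of radius $\rho$ meets at most $\lambda$ of the polygons of diameter at least $\rho$. In particular, each point lies in at most $\lambda$ polygons.

Indeed, shrink each such polygon to diameter $\rho$ about a point it shares with the disk. This gives interior-disjoint disks of radius $\rho/\alpha$ inside a disk of radius $2\rho$.

### Simplicial partitions

Let $S$ be a set of $s$ points in $\mathbb R^3$, and let $\sqrt s\le k\le s/2$. In $O(s\log s)$ time one can partition $S$ into classes of size between $k$ and $2k$, each enclosed in a simplex, so that any plane avoiding the vertices of the simplices meets $O((s/k)^{2/3})$ of them [Ma92].

We apply this to lifted sites $\hat x=(x,\|x\|^2)$. The lift of a circle lies in a plane.

### A structure with slow updates

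Fix $\delta>0$. A set of up to $s$ pairwise noncrossing points, segments and circular arcs can be maintained with $O(s^\delta)$ amortized update time, so that an object nearest to a query point is found in $O(\log s)$ time.

This is the structure of Agarwal, Efrat and Sharir [AES99]. It applies to continuous bivariate functions of constant description complexity whose lower envelopes have linear complexity. Distances to noncrossing arcs have this property [Ya87]. Shared endpoints and other degeneracies are removed symbolically, by shortening and perturbing the arcs.

## 4. An incidence lemma

Let $\mathcal D$ be a finite set of open disks. A disk $D\in\mathcal D$ *touches* a cell $\sigma$ if $\sigma$ contains a point of $\partial D$ that lies in no disk of $\mathcal D$.

**Lemma 6.** Consider $m$ fat cells with disjoint interiors, and let $\mu\ge2$. One can declare $O(m/\mu)$ cells *heavy*, and the others *light*, so that for every $\mathcal D$, the number of pairs $(D,\sigma)$ in which $D$ touches a light cell $\sigma$ is at most
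$$4\lambda|\mathcal D|+O(\mu^3m).$$

*Proof.* **A cover by disks.** We use guard points, as in [dB+03]. For each cell, of diameter $d$, place a $5\times5$ grid of guards with spacing $d$, centered at a point of the cell.

A closed disk of radius at least $d$ that meets the cell contains a disk of radius $d$ that meets the cell. The center of this smaller disk is within $2d$ of the grid center, so a guard lies in its interior.

The circumdisks of a Delaunay triangulation of all guards cover all cells and have no guard in their interiors. Each therefore meets only cells whose diameter exceeds its radius, and there are at most $\lambda$ of these. Enlarging the circumdisks slightly gives a family $\mathcal C$ of $O(m)$ open disks that covers the cells, with each disk meeting at most $\lambda$ cells.

Call a cell heavy if it meets more than $\mu$ disks of $\mathcal C$. There are $O(m/\mu)$ heavy cells.

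**Triples.** Suppose $D$ touches $t_D$ light cells. For each such cell $\sigma$, choose a witness point $w_\sigma\in\sigma\cap\partial D$ lying in no disk of $\mathcal D$. Also choose $C_\sigma\in\mathcal C$ containing $w_\sigma$.

Join two of these cells $\sigma,\sigma'$ if $C_\sigma$ meets $\sigma'$ or $C_{\sigma'}$ meets $\sigma$. This graph has average degree at most $2(\lambda-1)$, so it has an independent set of size at least $t_D/(2\lambda)$. Within that set, $C_\sigma$ contains no witness other than $w_\sigma$. Divide the set into $u_D$ disjoint triples, leaving at most two cells over. Then
$$t_D\le2\lambda(3u_D+2).\tag{2}$$

Keep each disk of $\mathcal C$ independently with probability $1/\mu$. A triple *survives* if, for each of its cells $\sigma$, the disk $C_\sigma$ is kept and is the only kept disk containing $w_\sigma$. Each witness lies in at most $\mu$ disks of $\mathcal C$, so a triple survives with probability at least
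$$\mu^{-3}(1-1/\mu)^{3\mu}\ge\frac1{64\mu^3}.$$

Let $s_D$ be the number of surviving triples of $D$. Form a bipartite graph $G$ by joining each $D$ to the $3s_D$ distinct disks $C_\sigma$ of these triples.

**Planarity.** Draw an edge $(D,C)$ with witness $w$ as two segments, joining $w$ to the centers of $D$ and $C$. Consider another edge $(D',C')$ with witness $w'$, where $D'\ne D$ and $C'\ne C$. Then $w'\notin D\cup C$ and $w\notin D'\cup C'$. In particular, $w\ne w'$.

The center of $C$ is strictly closer to $w$ than to $w'$, and the center of $D$ is at least as close to $w$ as to $w'$. The symmetric statements hold for $C'$ and $D'$. So the two edges lie on opposite sides of the bisector of $w$ and $w'$. They could meet only at a common center of $D$ and $D'$ on that bisector, which would force $D=D'$.

Thus edges without a common endpoint are disjoint. This persists under a small perturbation of the drawing, so $G$ is planar by the Hanani–Tutte theorem [Tu70].

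A simple bipartite planar graph has at most twice as many edges as vertices. Hence
$$3\sum_D s_D\le2\,|\{D:s_D>0\}|+2|\mathcal C|,$$
which gives $\sum_D s_D\le2|\mathcal C|$. Taking expectations gives $\sum_D u_D\le128\mu^3|\mathcal C|$. Now sum (2) over $D$. ∎

## 5. The data structure

We describe a structure $\mathsf{NN}(N)$ that starts empty and handles any sequence of operations with at most $N$ insertions. A site is *live* from its insertion to its deletion. Coincident sites are merged using a dictionary.

Fix an integer $J\ge100$. From now on, $O(\cdot)$ hides absolute constants, while $O_J(\cdot)$ may depend on $J$. If $N$ is below a sufficiently large constant $N_0(J)$, we use a plain list. Otherwise put
$$f=\lceil N^{1/J}\rceil,\qquad r=f^{28},\qquad k=f^{60},\qquad K=kr=f^{88},\qquad M_j=Kf^j,\qquad B=448\lambda+1.$$

### 5.1 Components

The structure consists of a *queue*, a *buffer*, and *levels* $1,\dots,J$. The queue is empty between operations. The buffer is an instance of $\mathsf{NN}(K)$.

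Each existing level is a partition of a square into fat cells. Each cell $\sigma$ has an integer *load*, a collection of *pods*, and its own instance of $\mathsf{NN}(K)$. We call these instances and the buffer the *local structures*.

A pod is a set of sites together with a compact connected *region* in $\sigma$ that contains them. We maintain two invariants.

- Each live site is *assigned* to exactly one place: the queue, the buffer, or a pod.
- The local structure of $\sigma$ stores only live sites lying in $\sigma$. It stores all sites assigned to pods of $\sigma$, and it may also store sites that are now assigned elsewhere.

### 5.2 Making pods

Suppose we are to make pods from a set $S$ of at most $K$ sites in a cell $\sigma$. If $|S|<2k$, we *evict* all of $S$, meaning that we put its sites in the queue.

Otherwise, compute a simplicial partition of the lifted sites with parameter $k$. For each closed simplex $\Delta$, consider the set $\{x\in\sigma:\hat x\in\Delta\}$. It has at most $c_0$ connected components, for an absolute constant $c_0$. Each is bounded by $O(1)$ points, segments and circular arcs.

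Divide the class of $\Delta$ among these components, and put $\eta=1/(12c_0J)$. A component receiving at least $\eta k$ sites becomes the region of a pod with those sites. The other sites are evicted.

Each pod therefore starts with between $\eta k$ and $2k$ sites, its *original sites*. The call evicts at most $2k+c_0\eta|S|$ sites. The region of a pod never changes.

### 5.3 Updates

To **delete** a site, remove it from its assigned place and from every local structure that stores it. Each site keeps pointers to these structures. By (Density), there are at most $\lambda J+1$ of them.

To **insert** a site, put it in the queue and process the queue.

To **process the queue**, repeatedly move one site from the queue into the buffer and increment a counter $T$, until the queue is empty. Whenever $T$ becomes a multiple of $K$, let $j\ge1$ be the largest integer with $M_{j-1}\mid T$. Collect all sites assigned to the buffer or to levels below $j$. Discard those levels, start a new buffer, and give the collected sites to level $j$ as a *batch*. Lemma 9 will show that $j\le J$.

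A batch for level $j$ has at most $M_{j-1}$ sites. The level receives fewer than $f$ batches before it is discarded.

A new level starts as one square cell of load zero that contains its first batch. If a later batch does not fit in the square, enlarge the square concentrically by a sufficient factor of at least $3$. Tile the added part with four rectangles in a pinwheel pattern. They have side ratio at most $2$ and become cells of load zero.

Distribute the batch among the cells by point location. For each cell $\sigma$ receiving a nonempty set $S$, increase its load by $|S|$ and proceed as follows.

- If the load is at most $K$, insert the sites of $S$ into the local structure, skipping those already there. Make pods from $S$.
- Otherwise, collect $S$ and all sites assigned to pods of $\sigma$. Discard the pods and the local structure. Split $\sigma$ into fat cells, each receiving at most $K/2$ of the collected sites. For each new cell, build a local structure on its sites, make pods from them, and set the load to their number.

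A *phase* of a level starts once a batch has been processed. It ends when the next batch arrives or the level is discarded. No cell or pod of the level is created during a phase.

We record three consequences of these rules.

**(F1)** Level $j$ has $O(f^j)$ cells. Over all levels, sites are placed into cells at most $3JT$ times.

Indeed, a cell starts with load at most $K/2$. When it is split, its load is thus at most twice the number of arrivals since its creation. The split makes $O(\text{load}/K)$ cells. Level $j$ receives at most $M_j$ sites per lifetime and at most $T$ sites overall.

**(F2)** Each local structure receives at most $K$ insertions.

**(F3)** The pods of a cell come from at most $r$ simplices, so a cell has $O(r)$ pods. A plane avoiding the vertices of these simplices meets the simplices of $O(f^{19})$ pods.

Indeed, the pods were made from at most $f$ sets, whose sizes $s_i$ sum to at most $K$. By concavity, $\sum_i(s_i/k)^{2/3}\le f^{1/3}r^{2/3}=f^{19}$.

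### 5.4 Queries

We perturb the query point $q$ symbolically by independent infinitesimals in its two coordinates. A site nearest to the perturbed point is also nearest to the original one.

The perturbed $q$ lies on no cell boundary. Also, two pod regions are equally distant from $q$ only if they have a common nearest point. This holds because two semialgebraic distance functions that agree at a generic point agree in a neighborhood, and their common value and gradient determine the nearest point.

In each level, the cell containing $q$, if there is one, is the *home cell*. The *pod distance* of any other cell is the distance from $q$ to the nearest region among its current pods. By (Density), at most $\lambda$ cells of a level have the same finite pod distance.

**Lemma 7.** With $O_J(M_{j-1}\log N)$ total work per phase of level $j$, we can support the removal of pods and answer the following query in $O_J(\log N)$ time: find the home cell and the $B+\lambda$ other cells of smallest finite pod distance, each with its nearest pod. If fewer such cells exist, all are returned.

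*Proof.* Let $m=O(f^j)$ be the number of cells. A static point-location structure finds the home cell. For pods in other cells, the distance to the region equals the distance to its boundary.

By (Density), each cell meets at most $\lambda$ cells at least as large as itself, so only $O(m)$ pairs of cells intersect. The pod boundaries therefore form an arrangement with $O(mr^2)$ vertices, each lying on $O(r)$ boundary arcs. Cut the arcs at these vertices. A sweep produces the resulting $O(mr^3)\le N^2$ pieces in $O_J(mr^3\log N)$ time. Any two pieces are identical or noncrossing.

Order the cells arbitrarily and build a balanced $f$-ary tree on them. For each node and each interval of its children, store the pieces belonging to the corresponding cells in a slow-update structure with $\delta=1/(2J)$. Identical pieces are stored once, with a list of their owners.

Each piece occurs in $O(Jf^2)$ structures and costs $O_J(f)$ to insert into or remove from each. The total is
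$$O_J(mr^3f^3)=O_J(f^{j+87})=O_J(M_{j-1}).$$

Find the required cells one at a time. Excluding the home cell and the cells already found leaves $O(1)$ intervals of cells. These are unions of $O(J)$ stored sets, each of which we query. ∎

A **query** repeats the following round.

1. Apply Lemma 7 to every existing level $j$. Let $d_j$ be the pod distance of the $(B+\lambda)$-th cell, or $\infty$ if there is none. Put $d=\min_jd_j$, with $d=\infty$ if no level exists.
2. Query the buffer and the local structures of all cells found, including the home cells. Let $\rho$ be the smallest distance returned, or $\infty$ if no site is returned.
3. If $\rho\le d$, return the best site found, or report that the set is empty.
4. Otherwise an *event* occurs. Take a level with $d_j=d$. In each of its first $B$ listed cells, *open* the nearest pod: remove the pod and put its live sites in the queue. Leave these cells' local structures unchanged. Process the queue and start another round.

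Every live site is either stored in a structure searched in step 2 or lies at distance at least $d$ from $q$. So the answer in step 3 is correct.

In step 4 we have $\rho>d$, so every live site is at distance at least $d$. The first $B$ cells have pod distance strictly less than $d$, because at most $\lambda$ cells can tie. Hence every event has an open *event disk*, centered at $q$ with radius slightly less than $d$, such that:

> **(E)** The event disk meets the regions of all $B$ opened pods, and it contains no site that is live at the time of the event.

These disks are used only in the analysis. We choose their radii generically, so that the disks are distinct and their lifted planes avoid all simplex vertices.

## 6. Analysis of the data structure

Stop the execution at any moment, and regard all current phases as ending then. Let $I$, $X$ and $Q$ be the numbers of insertions, deletions and queries issued to this instance so far.

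An event is *easy* if one of its pods has had all its original sites deleted by the end of the phase in which the event occurs. Otherwise it is *hard*.

**Lemma 8.** A phase of a level with $m$ cells has $O(mf^{26})$ hard events.

*Proof.* Apply Lemma 6 with $\mu=f^2$. Each pod is opened at most once, so only $O(mr/f^2)=O(mf^{26})$ events involve a heavy cell. Let $E_0$ be the number of remaining hard events.

Sample each of these independently with probability $f^{-20}$. Let $\mathcal D$ be the set of sampled event disks, and let $U$ be their union.

Consider a pod opened by a sampled event. Its region meets $U$. The region also contains a site that is live throughout the phase, and by (E) this site lies outside $U$. Since the region is connected, it contains a point of $\partial U$. That point lies on the boundary of some $D\in\mathcal D$, so $D$ touches the pod's cell $\sigma$. Charge the pod to the pair $(D,\sigma)$. In total, $B|\mathcal D|$ pods are charged.

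We next bound the charge to a single pair. The simplices of a cell have at most $4r$ vertices, and planes avoiding these vertices split them in $O(r^3)$ ways. Each split determines which simplices the plane meets. By (F3), these simplices carry $O(f^{19})$ pods.

Call the cell *crowded* if, for some split, at least $112$ of these pods belong to sampled events. Different pods of one cell never belong to the same event. So the probability that the cell is crowded is at most
$$O(r^3)\cdot\big(O(f^{19})\,f^{-20}\big)^{112}=O(f^{84-112})=O(1/r).$$
The number $Y$ of pods in crowded cells therefore has expectation $O(m)$.

Every pod charged to $(D,\sigma)$ has a simplex that meets the lifted plane of $D$. If $\sigma$ is not crowded, the pair thus receives fewer than $112$ charges. Lemma 6 now gives
$$B|\mathcal D|\le Y+112\big(4\lambda|\mathcal D|+O(f^6m)\big).$$
Since $B=448\lambda+1$, this says $|\mathcal D|\le Y+O(f^6m)$. Taking expectations gives $E_0f^{-20}=O(f^6m)$. ∎

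**Lemma 9.** At all times, $T\le2I+O(J^2X)$, and the total number $E$ of events is at most $T$. No level beyond $J$ is ever needed.

*Proof.* Consider any moment before a level beyond $J$ is first used. Level $j$ has had at most $T/M_{j-1}$ phases.

*Hard events.* By Lemma 8 and (F1), their number is
$$\sum_{j=1}^J\frac{T}{kf^{27+j}}\cdot O(f^{j+26})=O\Big(\frac{JT}{kf}\Big).$$

*Easy events.* Charge each easy event to the deletions of the original sites of one exhausted pod. There are at least $\eta k$ such deletions.

We claim that a deletion is charged at most once per level. Suppose a pod charges the deletion of $p$. The pod was created before that deletion, and it was opened in the phase containing the deletion or in a later phase. So the pod existed at the start of the phase containing the deletion, and $p$ was assigned to it then. This determines the pod uniquely.

There are thus at most $JX/(\eta k)=O(J^2X/k)$ easy events. Altogether,
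$$E=O\Big(\frac{J^2X}{k}+\frac{JT}{kf}\Big).\tag{3}$$
Since $X\le T$, this is at most $T$ when $N\ge N_0(J)$.

*Evictions.* Each batch makes pods at most once per cell. By (F1), the number of evictions is at most
$$c_0\eta\cdot3JT+\sum_{j=1}^J\frac T{M_{j-1}}\cdot O(kf^j)\le\frac T4+O\Big(\frac{JT}f\Big).$$

Every entry into the queue is an insertion, an eviction, or one of the at most $2kB$ sites released by an event. By (3),
$$T\le I+\frac T4+O\Big(\frac{JT}f\Big)+O(J^2X).$$
For $N\ge N_0(J)$, the third term is at most $T/4$. This gives the claimed bound on $T$.

Finally, $T=O(J^2N)$ stays far below $M_J\ge KN$, so no level beyond $J$ is reached. ∎

In particular, queue processing and queries terminate.

### Proof of Theorem 2

Define the *weight* of an operation sequence by
$$W=I+Q+J^2X.$$
A deletion may cause many reinsertions, but it causes only $O(J)$ recursive deletions. The weight accounts for this asymmetry.

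By (F1) and Lemma 9, all local structures together receive

- at most $(3J+1)T=O(J)(I+J^2X)$ insertions,
- at most $(\lambda J+1)X$ deletions, and
- $O(J)(Q+E)=O(J)\,W$ queries.

Their total weight is therefore at most $aJW$, where **$a$ is an absolute constant**.

The work outside the local structures is $O_J(W\log N)$. Indeed, placements, splits and pod construction cost $O_J(T\log N)$ by (F1). The structures of Lemma 7 cost
$$\sum_{j=1}^J\frac{T}{M_{j-1}}\cdot O_J(M_{j-1}\log N)=O_J(T\log N).$$
Each deletion and each query round costs $O_J(\log N)$. Discarding a structure is charged to its construction.

Let $\tau(N)$ be the worst-case total time per unit of weight for $\mathsf{NN}(N)$. By (F2),
$$\tau(N)\le aJ\,\tau(K)+O_J(\log N),$$
where $K\le N^{89/J}$ for $N\ge N_0(J)$. Given $\varepsilon>0$, choose $J$ so large that
$$aJ\,(89/J)^{1+\varepsilon}\le\tfrac12.$$
Induction on $N$ then gives $\tau(N)=O_J(\log^{1+\varepsilon}N)$. Each operation has weight at most $J^2$, which is a constant.

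For the space bound, use the weight $I+J^2X$ instead. By Lemma 9, the bounds on $T$ and on the number of local updates do not depend on $Q$. The nonrecursive space is $O_J(T\log N)$. The same recurrence gives space $O_J(N\log^{1+\varepsilon}N)$.

It remains to replace $N$ by the current size. Whenever we rebuild with $n_0$ live sites, we insert them into a new $\mathsf{NN}(2n_0+2)$, and we rebuild again after $\lfloor n_0/2\rfloor+1$ updates. This changes the amortized bounds by a constant factor. ∎
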